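\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\req}{\mathsf{req}}
\newcommand{\df}{\mathsf{def}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}

\title{$O(k+\log q)$-Approximation Algorithm for\\ Node-Weighted Survivable Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Node-Weighted Survivable Network Design problem (NW-SNDP), the input is an undirected graph with vertex weights, together with edge-connectivity requirements of at most $k$ among $q$ terminals. The task is to select a minimum-weight vertex set whose induced subgraph meets all the requirements. The case $k=1$ is the node-weighted Steiner forest problem, which already contains Set Cover.

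The best known ratio for general $k$ has been $O(k\log q)$ [Nutov, SICOMP'10], which pays the Set Cover factor once for each unit of connectivity. We show that this factor needs to be paid only once. For every fixed $\eta>0$, we give a deterministic polynomial-time algorithm with ratio $(1+\eta)\ln q+O_\eta(k)$. Unless $\mathrm{P}=\mathrm{NP}$, this is optimal up to a constant factor for $k=O(\log q)$, and its leading constant is optimal for $k=o(\log q)$. For $k=1$ we obtain $\ln q+O(\log\log q)$, which also improves the ratio $(1.35+\eta)\ln q$ for node-weighted Steiner tree [Guha--Khuller, Inf.\ Comput.'99]. Our starting point is the reduction from covering Halo-families to partial Set Cover of [Chan--Laekhanukit--Wei--Zhang, 2019]. We apply it to the moats of a primal-dual algorithm, and we let a single Set Cover instance serve all connectivity levels at once.
\end{abstract}

\section{Introduction}

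A network that must survive link failures needs several edge-disjoint paths between its terminals. When the costs lie on the edges, Jain's algorithm \cite{Jain} finds such a network within a factor $2$ of the optimum. In many applications, however, the expensive items are routers or relay stations, and one of them supports many links. This sharing makes the problem harder, since it encodes Set Cover even when one path per pair suffices \cite{KR}.

We study the {\em Node-Weighted Survivable Network Design} problem (NW-SNDP). An instance consists of an undirected graph $G=(V,E)$, weights $w(v)\ge0$, and integer requirements $0\le r(u,v)\le k$ on the pairs of a set of $q$ terminals. We seek a minimum-weight set $X\subseteq V$ such that $G[X]$ has $r(u,v)$ edge-disjoint $u,v$-paths for every pair. Klein and Ravi \cite{KR} gave a $2\ln q$-approximation for $k=1$. Nutov \cite{Nutov10} obtained $O(k\log q)$ in general by raising the connectivity in $k$ steps, each of cost $O(\log q)$ times the optimum. To our knowledge, this bound has not been improved. There are separate reasons for the factors $k$ and $\log q$, and the question is whether they have to multiply.

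We show that they do not, by giving an $O(k+\log q)$-approximation algorithm. It builds on an idea that Chan, Laekhanukit, Wei and Zhang \cite{CLWZ} used for $k$-connected directed Steiner tree on quasi-bipartite graphs. They separate the cost of covering the Halo-family of a core into a private inner part and one outer edge, which many cores may share. The cores become the elements of a Set Cover instance, the shared edges become its sets, and one round covers a constant fraction of the elements for a constant times the optimum. In our setting the shared objects are vertices. We arrange the rounds so that each of them helps every connectivity level, and then $O(k+\log q)$ rounds suffice in total.

\subsection{Related Works}

For edge costs, the primal-dual method for uncrossable families is due to Williamson, Goemans, Mihail and Vazirani \cite{WGMV}. Goemans et al.\ \cite{GGPSTW} obtained ratio $O(\log k)$ by always treating the sets of largest deficiency. We use their framework, including laminar witness families. Halo-families go back to Kortsarz and Nutov \cite{KN} and Fakcharoenphol and Laekhanukit \cite{FL}.

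For node-weighted Steiner tree, Guha and Khuller \cite{GK} improved the ratio of \cite{KR} to $(1.35+\eta)\ln q$. The lower bound inherited from Set Cover is $(1-\eta)\ln q$, unless $\mathrm{P}=\mathrm{NP}$ \cite{DS}. For large $k$, Nutov \cite{Nutov10} showed that a polylogarithmic ratio for NW-SNDP, even with two terminals, would give a polylogarithmic ratio for the densest $\ell$-vertex subgraph problem. Chekuri, Ene and Vakilian \cite{CEV} obtained ratio $O(k)$ in planar and minor-closed families. The $O(k\log|V|)$ bound has been extended to activation costs and to prize-collecting problems \cite{Nutov13,Fukunaga}. Recently, Belgi and Nutov removed the dependence on $k$ for minimum-cost $k$-connected spanning subgraphs \cite{BN1} and for power and activation edge multicovers \cite{BN2}. Those results concern spanning or degree requirements and do not apply to NW-SNDP.

Three further ideas have precedents. Improving an expensive initial solution, at a price logarithmic in its ratio, is the principle of Zelikovsky's relative greedy algorithm \cite{Zel}. Keeping the schedule of one moat-growing run while the graph changes appears in the work of Gupta, Kumar, P\'al and Roughgarden \cite{GKPR}. Exponential weights on residual demands are standard for covering problems \cite{PST}.

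\subsection{Technical Difficulties}

For Set Multicover, it is easy to see why $k$ and $\log q$ should add: every round of purchases helps the elements of all residual demands. Three obstacles arise when the elements are cuts.

\begin{itemize}
\item {\bf Only the Top Level Is Uncrossable.} The sets of deficiency $j$ can be uncrossed only after all larger deficiencies have been removed. This seems to force us to finish one level before starting the next. We instead keep a tentative, unpaid solution for every level and use it to define the family of the level below.

\item {\bf Private Costs Accumulate.} In \cite{CLWZ}, progress is the number of cores, and the inner parts are bought again in every round. With many levels active, this would bring back the product $k\log q$. We measure progress by the {\em cost} of the tentative solutions, and each of them is replaced in every round. For this purpose we use moats in place of Halo-sets, each weighted by the time for which it grows.

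\item {\bf A Vertex May Be Shared at Different Times.} A vertex next to many moats at once is a useful set in the Set Cover instance. A vertex that meets many moats one after another is not, although the optimum still pays for it only once. We show that, apart from moats that are about to disappear, a vertex $v$ meets moats for a total time of only $O(w(v))$.
\end{itemize}

\subsection{Our Result}

Let $\Delta$ be the maximum degree of a vertex of positive weight, and put $\mu=\min\{q,\Delta\}$.

\begin{theorem}\label{thm:main}
For every fixed $0<\eta\le1$, NW-SNDP admits a deterministic polynomial-time algorithm with approximation ratio
\[
(1+\eta)\ln\mu+2^{O(1/\eta)}\,k .
\]
In particular, it admits an $O(k+\log q)$-approximation algorithm.
\end{theorem}

For $k=1$, the same subroutine gives a smaller second-order term.

\begin{theorem}\label{thm:forest}
For $\mu\ge3$, the node-weighted Steiner forest problem admits a deterministic polynomial-time algorithm with approximation ratio $\ln\mu+O(\log\log\mu)$.
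\end{theorem}

Together with the Set Cover lower bound, Theorem~\ref{thm:main} determines the approximability of NW-SNDP up to a constant factor for $k=O(\log q)$, and up to a factor $1+o(1)$ for $k=o(\log q)$. For larger $k$ our ratio is $O(k)$. We do not prove a matching lower bound in that range, but we know of no $o(k)$ ratio even for two terminals. Appendix~\ref{app:activation} extends the result to activation costs.

\section{Preliminaries}

Graphs may have parallel edges. An edge {\em crosses} a set $S$ if exactly one of its ends is in $S$, and $d_A(S)$ is the number of edges of $A$ that cross $S$. An edge set {\em covers} a family if each member is crossed by one of its edges. A set $S$ {\em splits} a set $K$ if $K\cap S$ and $K\setminus S$ are both nonempty.

\subsection{Problem Definitions}

\paragraph*{NW-SNDP.}
We assume that the instance is feasible, so $k\le|E|$, and that $\Delta\ge1$, since otherwise it is trivial. We fix an optimal solution $X^*$ and write $\opt=w(X^*)$.

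\paragraph*{Links.}
Subdivide every edge of $G$ once, and call the resulting graph $(U,L)$. Its edges are called {\em links}. Each link has exactly one end in $V$, its {\em owner}. For $R\subseteq V$, let $L(R)$ be the set of links owned by vertices of $R$. A path between two vertices of $V$ uses both links of every edge that it traverses. Hence $L(R)$ meets the requirements if and only if $G[R]$ does.

Given a set $R$ of vertices already bought, let $\cost_R(e)$ be zero if $e\in L(R)$, and the weight of the owner of $e$ otherwise. Put $\cost_R(A)=\sum_{e\in A}\cost_R(e)$. Thus a vertex outside $R$ is charged once for each of its links in $A$. Adding the owners of $A$ to $R$ increases $w(R)$ by at most $\cost_R(A)$, and enlarging $R$ never increases a cost.

\subsection{Deficient Sets, Cores and Moats}\label{sec:moats}

For $S\subseteq U$, let $\req(S)$ be the largest requirement of a pair separated by $S$, or zero if there is no such pair. For $A\subseteq L$, define
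\[
\df_A(S)=\req(S)-d_A(S),\qquad \df(A)=\max_{S\subseteq U}\df_A(S),\qquad \F_j(A)=\{S:\df_A(S)=j\}.
\]
By Menger's theorem, $\df(A)$ is the largest shortfall in the connectivity of a pair, and $A$ meets the requirements exactly when $\df(A)=0$.

We use $\F_j(A)$ only when $j\ge1$ and $\df(A)\le j$. In that case, for $I\subseteq L\setminus A$, the family $\F_j(A\cup I)$ consists of the members of $\F_j(A)$ crossed by no link of $I$. In particular, $I$ covers $\F_j(A)$ if and only if $\df(A\cup I)\le j-1$. The inclusion-minimal members of a family are its {\em cores}.

\paragraph*{Moat growing.}
The following process from \cite{WGMV} takes as input $A$, $j$ and $R$, where $\df(A)\le j$. The links of $L\setminus A$ are {\em available}. Each has a {\em load}, initially zero, and is {\em tight} when its load equals its cost under $\cost_R$. Let $T(t)$ be the set of tight links at time $t\ge0$. The {\em moats} at time $t$ are the cores of $\F_j(A\cup T(t))$, and $\M(t)$ is the set of these moats. The load of an available link grows at a rate equal to the number of moats that it crosses.

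A tight link crosses no moat, so loads never exceed costs. Since $\df(L)=0$, every moat is crossed by an available link. The moats change only when a link becomes tight, so after at most $|L|$ such {\em events} no moat is left. We write
\[
\nu(t)=|\M(t)|,\qquad Y=\int_0^\infty\nu(t)\,dt .
\]

\section{Properties of Deficient Sets and Moats}

The facts in this section are standard. We give them in the form needed later.

\begin{lemma}[Uncrossing]\label{lem:uncross}
Let $j\ge1$, $\df(A)\le j$ and $S,S'\in\F_j(A)$. Then $\F_j(A)$ contains both $S\cap S'$ and $S\cup S'$, or both $S\setminus S'$ and $S'\setminus S$.
\end{lemma}
\begin{proof}
The function $\req$ is weakly supermodular \cite{GGPSTW,Jain}: for at least one of the two pairs $(P,Q)$ in the statement, $\req(S)+\req(S')\le\req(P)+\req(Q)$. For both pairs and every link set $B$,
\begin{equation}\label{eq:cut}
d_B(P)+d_B(Q)\le d_B(S)+d_B(S').
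\end{equation}
Hence $\df_A(P)+\df_A(Q)\ge2j$ for one of the pairs, and neither term exceeds $j$.
\end{proof}

\begin{lemma}[Cores Are Not Split]\label{lem:cores}
Let $j\ge1$ and $\df(A)\le j$. No member of $\F_j(A)$ splits a core. The cores are pairwise disjoint and can be computed in polynomial time.
\end{lemma}
\begin{proof}
If a member $S$ splits a core $C$, then Lemma~\ref{lem:uncross} puts $C\cap S$ or $C\setminus S$ in $\F_j(A)$, contrary to minimality. Disjointness follows. The members of $\F_j(A)$ are the source sides of minimum $u,v$-cuts, over the ordered pairs whose connectivity in $A$ is $r(u,v)-j$. One maximum flow gives the minimal source side for each such pair, and the cores are the minimal sets among these.
\end{proof}

\begin{lemma}[Basic Properties of Moats]\label{lem:moats}
Consider moat growing with input $A,j,R$.
\begin{enumerate}
\item[(a)] For $t\le t'$, every member of $\F_j(A\cup T(t'))$ contains a moat of time $t$ and splits none. In particular, two intersecting moats are nested, and the later one contains the earlier one.
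\item[(b)] If $\df(B)\le j-1$, then every moat is crossed by a link of $B\setminus A$, and $Y\le\cost_R(B)$.
\item[(c)] If $xy$ is an available link of cost $c$, and $x$ lies in a moat at every time in $[t,t+c]$, then $x$ and $y$ lie in the same moat at time $t+c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $\F_j(A\cup T(t'))\subseteq\F_j(A\cup T(t))$ and Lemma~\ref{lem:cores}.

For (b), a moat $S$ satisfies $d_B(S)\ge\req(S)-j+1>d_A(S)$, so a link of $B\setminus A$ crosses it. The total load on $B\setminus A$ therefore grows at rate at least $\nu(t)$, and it never exceeds $\cost_R(B)$.

For (c), the moats containing $x$ increase with time by (a). If the one at time $t+c$ misses $y$, then $xy$ crosses a moat throughout $[t,t+c]$. It is then tight at time $t+c$ and still crosses a moat, which is impossible.
\end{proof}

\section{Our Algorithm and Its Overview}

The algorithm alternates between two operations. An {\em improvement round} buys a few widely shared vertices and makes the tentative solutions of all levels cheaper. A {\em commitment} buys the tentative solution of the top level. We describe both here and deduce the theorems. Section~\ref{sec:cover} constructs the improvement round.

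\subsection{Augmenting All Levels at Once}

A {\em state} consists of a set $R\subseteq V$, an integer $0\le h\le k$, and link sets $A_1,\dots,A_h$ such that
\[
\df(L(R))\le h\qquad\text{and}\qquad \df(A_j)\le j-1\quad(1\le j\le h).
\]
We always write $A_{h+1}=L(R)$. This set has cost zero, and $\df(A_{j+1})\le j$ holds for all $1\le j\le h$. Only $R$ has been paid for. For an integer $b\ge2$, the {\em potential} of the state is
\[
\Psi=\sum_{j=1}^{h}b^{\,j-h}\,\cost_R(A_j).
\]
A small potential means that the next unit of connectivity is cheap. The solution that goes $i$ units further may be $b^i$ times as expensive.

\begin{lemma}[Initial Solution]\label{lem:init}
One can find in polynomial time a link set $A$ with $\df(A)=0$ and $\opt\le\cost_\emptyset(A)\le4k\mu\cdot\opt$.
\end{lemma}
\begin{proof}
Apply Jain's $2$-approximation for edge-weighted survivable network design \cite{Jain} to $(U,L)$ with costs $\cost_\emptyset$. The owners of its output form a feasible solution, which gives the lower bound. For the upper bound, we show that some feasible link set costs at most $2k\mu\cdot\opt$.

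First, $L(X^*)$ is feasible and costs at most $\Delta\cdot\opt$. Second, take a maximum spanning tree of the complete graph on the terminals, weighted by $r$. For each of its $q-1$ pairs $u,v$, take $r(u,v)$ edge-disjoint simple paths in $L(X^*)$. A path uses at most two links of each owner, so all these paths together cost at most $2k(q-1)\opt$. They form a feasible set. Indeed, a cut separating a pair $u,v$ also separates a pair on the tree path between them, and that pair has requirement at least $r(u,v)$.
\end{proof}

\begin{lemma}[Commitment]\label{lem:commit}
Let $h\ge1$. Adding the owners of $A_h$ to $R$ and decreasing $h$ by one gives a state. It increases $w(R)$ by at most $\Psi$, and the new potential is at most $b\Psi$.
\end{lemma}
\begin{proof}
The new set $L(R)$ contains $A_h$, so its deficiency is at most $h-1$. The added weight is at most $\cost_R(A_h)\le\Psi$. Each remaining coefficient of the potential is multiplied by $b$, and no cost increases.
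\end{proof}

\subsection{Algorithm via Improvement Rounds}

The next lemma is the main step. The parameter $\tau$ is a guess for $\opt$.

\begin{lemma}[Improvement Round]\label{lem:round}
Given a state, an integer $b\ge2$ and $\tau>0$, one can compute in polynomial time a new state with the same $h$, while increasing $w(R)$ by at most $(1+\ln b)\tau$. If $\tau\ge\opt$, then the new potential satisfies
\[
\Psi'\le\frac7b\,\Psi+8b^2\tau .
\]
\end{lemma}

For a fixed $b\ge49$ and a guess $\tau$, the algorithm is as follows.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
{\bf Algorithm 1: Node-Weighted Survivable Network Design}
\begin{enumerate}
\item Set $R=\emptyset$, $h=k$ and $A_1=\dots=A_k=A$, with $A$ from Lemma~\ref{lem:init}.
\item Perform $s=\lceil\ln(4k\mu)/\ln(b/7)\rceil$ improvement rounds.
\item While $h\ge1$, perform one commitment and then three improvement rounds.
\item Return $R$.
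\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Correctness and Overall Analysis}

For every $\tau$, the algorithm ends with $\df(L(R))=0$, so its output is feasible. If $\cost_\emptyset(A)=0$, the owners of $A$ are already optimal. Otherwise we fix $\delta>0$, try
\[
\tau=(1+\delta)^{-i}\cost_\emptyset(A)\qquad\bigl(0\le i\le\lceil\log_{1+\delta}(4k\mu)\rceil\bigr),
\]
and keep the best output. By Lemma~\ref{lem:init}, one of these guesses satisfies $\opt\le\tau\le(1+\delta)\opt$. We analyze that guess.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $7/b\le1/7$, Lemma~\ref{lem:round} shows that $i$ consecutive rounds turn a potential $\Psi$ into at most
\begin{equation}\label{eq:iterate}
(7/b)^i\,\Psi+10b^2\tau .
\end{equation}
We claim that $\Psi\le12b^2\tau$ before every commitment. Initially $\Psi\le2\,\cost_\emptyset(A)\le8k\mu\tau$, so Step~2 ends with $\Psi\le2\tau+10b^2\tau$. If the claim holds before a commitment, then $\Psi\le12b^3\tau$ after it. By \eqref{eq:iterate}, the next three rounds leave at most $12\cdot7^3\tau+10b^2\tau$. This is at most $12b^2\tau$ because $b\ge49$, and the claim follows.

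There are $s+3k$ rounds and $k$ commitments. Therefore
\[
w(R)\le\bigl((s+3k)(1+\ln b)+12b^2k\bigr)\tau
\le\left(\frac{1+\ln b}{\ln(b/7)}\,\ln\mu+O(b^2k)\right)\tau .
\]
Take $b=\lceil7e^{9/\eta}\rceil$ and $\delta=\eta/3$. The fraction is then at most $1+\eta/3$, and $(1+\eta/3)^2\le1+\eta$. This gives the stated ratio. The numbers of guesses and rounds are polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Here $h=1$, so $\Psi=\cost_R(A_1)$ does not depend on $b$, and we may change $b$ between rounds. Start with Step~1 and put $\Lambda_0=4\mu$, so that $\Psi\le\Lambda_0\tau$. As long as $\Lambda_i>60^6$, perform a round with $b_i=\lceil\Lambda_i^{1/3}\rceil$ and put $\Lambda_{i+1}=15b_i^2$. Since $\Lambda_i\le b_i^3$, Lemma~\ref{lem:round} gives $\Psi\le\Lambda_{i+1}\tau$ after this round.

From $b_i\le2\Lambda_i^{1/3}$ we get two bounds. First, $\Lambda_{i+1}\le60\Lambda_i^{2/3}\le\Lambda_i^{5/6}$, so there are $O(\log\log\mu)$ rounds. Second, $\Lambda_i/\Lambda_{i+1}\ge b_i/120$, so round $i$ costs at most $(\ln(\Lambda_i/\Lambda_{i+1})+6)\tau$. These logarithms add up to at most $\ln(4\mu)$. A final commitment costs $O(\tau)$. Taking $\delta=1/\lceil\log_2\mu\rceil$ completes the proof.
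\end{proof}

\section{Covering Moats via Set Cover}\label{sec:cover}

This section proves Lemma~\ref{lem:round}. We may assume $h\ge1$. Two structural lemmas are used before they are proved; their proofs are in Section~\ref{sec:structure}.

\subsection{The Reduction to Set Cover and Algorithm}

For each $j=1,\dots,h$, run moat growing with input $A_{j+1},j,R$. We mark its objects by the subscript $j$. For $v\in V$, let $\N_{j,v}(t)$ be the set of moats in $\M_j(t)$ that are crossed by an available link owned by $v$. We say that $v$ {\em serves} the moat $S$ at time $t$ in run $j$ if
\[
S\in\N_{j,v}(t)\qquad\text{and}\qquad|\N_{j,v}(t)|\ge b .
\]
Vertices of $R$ and vertices of weight zero serve nothing, because their available links are tight from the start.

The events cut the time axis of each run into intervals on which the moats do not change. Our Set Cover instance has an element $(j,P,S)$ for every run $j$, every such interval $P$, and every moat $S$ of that interval. The element has {\em mass} $b^{j-h}|P|$. Each vertex $v$ is a set of weight $w(v)$, and it contains the elements that it serves. Since $\df(A_j)\le j-1$, Lemma~\ref{lem:moats}(b) bounds the total mass by
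\begin{equation}\label{eq:mass}
W=\sum_{j=1}^h b^{j-h}Y_j\le\Psi .
\end{equation}

The round has three steps.
\begin{enumerate}
\item {\em Choose vertices.} Start with $R'=\emptyset$. Among the vertices with $0<w(v)\le\tau$, repeatedly add to $R'$ one that maximizes the newly served mass divided by $w(v)$. Stop when $\prod_{v\in R'}(1-w(v)/\tau)\le1/b$, or when none of these vertices serves a new element.

\item {\em Prune.} For each $j$, let $Z_j=L(R')\setminus A_{j+1}$. Start with $Z_j$ and all links that became tight in run $j$. Examine the tight links outside $Z_j$ in the reverse of the order in which they became tight, breaking ties arbitrarily. Delete a link if the remaining links still cover $\F_j(A_{j+1})$. Let $I_j$ be the set of surviving links outside $Z_j$.

\item {\em Update.} Simultaneously for all $j$, replace $A_j$ by $A_j'=A_{j+1}\cup Z_j\cup I_j$. Replace $R$ by $R\cup R'$.
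\end{enumerate}

The set $Z_j\cup I_j$ covers $\F_j(A_{j+1})$, so $\df(A'_j)\le j-1$ and the result is a state. Each run has at most $|L|$ events. Loads grow at rate $0$, $1$ or $2$, so the event times have polynomial bit size. Moats and pruning tests are computed by maximum flows. The round therefore takes polynomial time.

\subsection{Partial Covering}

\begin{lemma}[Most of the Mass Is Served]\label{lem:partial}
We have $w(R')\le(1+\ln b)\tau$. If $\tau\ge\opt$, then the mass not served by $R'$ is at most $2W/b+4b^2\tau$.
\end{lemma}
\begin{proof}
Before the last vertex is added, the product in Step~1 exceeds $1/b$. As $1-x\le e^{-x}$, the weight chosen up to then is less than $\tau\ln b$. The last vertex weighs at most $\tau$.

Now let $\tau\ge\opt$, and let $W^*$ be the mass not served by $X^*$. Apply Lemma~\ref{lem:unserved} below to each run. Since $\sum_j b^{j-h}\le2$, it gives
\[
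W^*\le W/b+4b^2\tau .
\]
Let $u$ be the unserved mass at some point of Step~1. The vertices of $X^*$ serve at least $u-W^*$ of it. Their total weight is at most $\tau$, so those of positive weight are all candidates. The next chosen vertex $v$ therefore serves new mass at least $(u-W^*)w(v)/\tau$, and $u-W^*$ becomes at most $(1-w(v)/\tau)(u-W^*)$. If the first stopping rule applies, we end with $u-W^*\le W/b$. If the second applies, we end with $u\le W^*$.
\end{proof}

\subsection{Cost Analysis}

Fix a run $j$ and a time $t$. Group the moats into {\em classes} by the finest equivalence relation in which, for every $v\in R'$, all members of $\N_{j,v}(t)$ are equivalent. Let $\nu'_j(t)$ be the number of classes. The next lemma shows that the pruned solution pays for classes and not for individual moats, although the moats were grown before $R'$ was chosen.

\begin{lemma}[Cost after Pruning]\label{lem:prune}
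For every $j$, we have $\cost_R(I_j)\le2\int_0^\infty\nu'_j(t)\,dt$.
\end{lemma}
\begin{proof}
All links of $I_j$ are tight at the end of the run, so
\[
\cost_R(I_j)=\int_0^\infty\sum_{S\in\M_j(t)}d_{I_j}(S)\,dt .
\]
We bound the integrand at a fixed time $t$. Put
\[
I=I_j\setminus T_j(t),\qquad \F=\F_j\bigl(A_{j+1}\cup Z_j\cup T_j(t)\bigr).
\]
Tight links cross no moat, so we may replace $I_j$ by $I$ in the integrand.

The set $I$ covers $\F$, because $Z_j\cup I_j$ covers $\F_j(A_{j+1})$. It is an inclusion-minimal cover. Indeed, when a link $e\in I$ was examined, all of $Z_j\cup T_j(t)\cup I_j$ was still present. Since $e$ was kept, some member of $\F_j(A_{j+1})$ is crossed by $e$ and by no other link of this set. That member belongs to $\F$.

Let $K_1,\dots,K_p$ be the unions of the classes, where $p=\nu_j'(t)$. They are pairwise disjoint. We check that a member $S\in\F$ splits no $K_i$. By Lemma~\ref{lem:moats}(a), it splits no moat. For $v\in R'$, the available links of $v$ form a star contained in $Z_j$, so the vertices of this star lie on one side of $S$. Each moat of $\N_{j,v}(t)$ contains a vertex of the star. All these moats are thus on the same side of $S$, as required. Moreover, $S$ contains a moat by Lemma~\ref{lem:moats}(a), and hence it contains some $K_i$.

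Every link of $I$ crosses a member of $\F$, so none has both ends in one $K_i$. By Lemma~\ref{lem:degree} below,
\[
\sum_{S\in\M_j(t)}d_I(S)=\sum_{i=1}^p d_I(K_i)\le2p. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
The bound on the added weight is in Lemma~\ref{lem:partial}. Suppose $\tau\ge\opt$. A class that contains a moat served by $R'$ has at least $b$ members. So $\nu'_j(t)$ is at most $\nu_j(t)/b$ plus the number of moats not served by $R'$ at time $t$. Integrating and applying Lemmas~\ref{lem:partial} and~\ref{lem:prune}, we get
\[
\sum_{j=1}^h b^{j-h}\cost_R(I_j)\le2\Bigl(\frac Wb+\frac{2W}b+4b^2\tau\Bigr)=\frac{6W}b+8b^2\tau .
\]
The links of $Z_j$ are free once $R'$ is bought, and $\cost_R(A_{h+1})=0$. Using \eqref{eq:mass}, we conclude that
\[
\Psi'\le\sum_{j=1}^h b^{j-h}\bigl(\cost_R(A_{j+1})+\cost_R(I_j)\bigr)
\le\frac\Psi b+\frac{6\Psi}b+8b^2\tau. \qedhere
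\]
\end{proof}

\subsection{Structural Properties of the Moats}\label{sec:structure}

The first lemma says that the optimum either serves a moat or can pay for it, apart from a small fraction of the moats. It concerns one run, so we drop the subscript $j$.

\begin{lemma}[Moats Not Served by the Optimum]\label{lem:unserved}
Let $\nu^*(t)$ be the number of moats at time $t$ that no vertex of $X^*$ serves. Then
\[
\int_0^\infty\nu^*(t)\,dt\le\frac Yb+2b^2\,\opt .
\]
\end{lemma}
\begin{proof}
Call a moat $S\in\M(t)$ {\em durable} at time $t$ if it is contained in a moat at every time in $[t,(1+1/b)t]$.

We first count the moats that are not durable. Take a moat of time $(1+1/b)t$ and go backwards through the events, using Lemma~\ref{lem:moats}(a) at each of them. This gives a nested chain of moats that ends in a durable moat of time $t$. Disjoint moats give disjoint chains. Hence at most $\nu(t)-\nu((1+1/b)t)$ moats of time $t$ are not durable. Their contribution to the integral is at most
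\[
Y-\frac{Y}{1+1/b}\le\frac Yb .
\]

Now let $S$ be durable at time $t$ and not served by $X^*$. Lemma~\ref{lem:moats}(b), applied to $B=L(X^*)$, gives a vertex $v\in X^*$ with $S\in\N_v(t)$. Since $v$ does not serve $S$, we have $|\N_v(t)|\le b-1$. Charge $S$ at time $t$ to such a vertex $v$. Each vertex is charged for at most $b-1$ moats at a time, and it remains to bound how long it is charged.

Fix a charged vertex $v$. It is not in $R$, so each of its available links costs $c=w(v)$. Suppose that $v$ is charged for $S$ at a time $t\ge2bc$. By durability, $S$ lies in a moat $S(t')$ for every $t'\in[t,t+2c]$, and these moats increase with $t'$. Some available link $vx$ crosses $S$. Either $v\in S$, or $x\in S$ and Lemma~\ref{lem:moats}(c) gives $v\in S(t+c)$. In both cases $v$ lies in a moat throughout $[t+c,t+2c]$.

Applying Lemma~\ref{lem:moats}(c) again, we see that both ends of every available link of $v$ lie in $S(t+2c)$. No later moat splits this set. Hence $\N_v(t')=\emptyset$ for all $t'\ge t+2c$.

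It follows that the times at which $v$ is charged lie in the union of $[0,2bc)$ and one interval of length $2c$. The total charge to $v$ is at most $(b-1)(2b+2)c\le2b^2w(v)$. Summing over $v\in X^*$ proves the lemma.
\end{proof}

The second lemma is the degree count of \cite{WGMV}. We need it for sets that need not be cores, so we include the proof.

\begin{lemma}[Degrees of Unsplit Sets]\label{lem:degree}
Let $j\ge1$ and $\df(A)\le j$, and let $I$ be an inclusion-minimal cover of $\F=\F_j(A)$. Let $K_1,\dots,K_p$ be disjoint nonempty sets such that every member of $\F$ contains one of them and splits none. Then $\sum_i d_I(K_i)\le2p$.
\end{lemma}
\begin{proof}
Assume $I\ne\emptyset$. By minimality, each $e\in I$ has a {\em witness} $S_e\in\F$ that is crossed by $e$ and by no other link of $I$. Choose the witnesses to minimize $\sum_e|S_e|$ and, subject to this, to maximize $\sum_e|S_e|^2$.

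We claim that they form a laminar family. Suppose that $S_e$ and $S_f$ intersect and neither contains the other. Let $P,Q\in\F$ be the pair given by Lemma~\ref{lem:uncross}. Applying \eqref{eq:cut} to single links shows that no link of $I\setminus\{e,f\}$ crosses $P$ or $Q$, and that each of $e,f$ crosses at most one of them. Both sets are crossed by $I$, so they can replace $S_e$ and $S_f$ as witnesses, in some order. If they are the two differences, the first sum decreases. Otherwise the first sum is unchanged and the second increases. Both cases contradict our choice.

Consider the inclusion tree of the witnesses, with the root $U$ added. Let $\varphi(x)$ be the smallest node containing $x\in U$. A link $xy$ crosses a witness exactly when the tree edge above that witness is on the path from $\varphi(x)$ to $\varphi(y)$. Each link of $I$ crosses only its own witness, so $\varphi$ maps $I$ bijectively onto the edges of the tree.

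The map $\varphi$ is constant on each $K_i$. Mark the nodes $\varphi(K_i)$, and let $p'\le p$ be their number. The sum $\sum_i d_I(K_i)$ is at most the total degree of the marked nodes. A witness without children contains some $K_i$ and is therefore marked. Thus every unmarked node has degree at least two, except that the root may have degree one. If the tree has $N$ nodes, the marked nodes have total degree at most
\[
2(N-1)-2(N-p')+1<2p. \qedhere
\]
\end{proof}

\section{Conclusion and Open Problems}

We have shown that in node-weighted network design the Set Cover factor is paid only once, with its optimal leading constant, and that each unit of connectivity adds only a constant to the ratio. This settles the approximability of NW-SNDP up to a constant factor whenever $k=O(\log q)$.

The main remaining question is whether the term $O(k)$ can be made sublinear. A positive answer would have to include the case of two terminals. Our analysis also compares the solution with the integral optimum, and it would be useful to have the same guarantee against a polynomial-size relaxation. Finally, we have not tried to optimize the constant in front of $k$, which is large.

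\appendix
\section{Activation Costs}\label{app:activation}

In the activation model of \cite{Nutov23}, each edge $e=uv$ has two costs $c_e^u,c_e^v\ge0$. In a solution $H\subseteq E$, a vertex $v$ pays the largest value $c_e^v$ over its edges in $H$, and the objective is the sum of these payments.

\begin{corollary}
Edge-connectivity survivable network design with these activation costs admits a deterministic $O(k+\log q)$-approximation algorithm.
\end{corollary}
\begin{proof}
Round each positive cost up to a power of two, and give every original vertex weight zero. For each rounded cost $\lambda$ that occurs at $v$, including zero, add a vertex $v_\lambda$ of weight $\lambda$ and join it to $v$ by a bundle of $k$ parallel edges. Replace each edge $uv$ by $u_\lambda v_{\lambda'}$, where $\lambda$ and $\lambda'$ are its rounded costs at $u$ and $v$. Keep the requirements.

Given an activation solution $H$, select the original vertices and the ends of the images of the edges of $H$. The positive weights selected at $v$ are distinct powers of two, so their sum is at most four times the payment of $v$. A simple path in $H$ lifts to a path that uses at most one edge of each bundle. The selected set is therefore feasible.

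Conversely, take a node-weighted solution and contract each $v$ with its vertices $v_\lambda$. This gives a feasible edge set whose activation cost is at most the weight of that solution. The corollary now follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
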